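\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{them}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\pa}{\partial}

\begin{document}
\title[On Einstein projective special K\"ahler manifolds]
{On Einstein projective special K\"ahler manifolds and the
Weil--Petersson metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a projective special K\"ahler manifold whose metric is
Einstein is locally symmetric, and we list the spaces that occur. The
result is local: neither completeness nor homogeneity is assumed. We
also prove, in every weight, that the Weil--Petersson metric of a
variation of Hodge structure of Calabi--Yau type over a
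quasi-projective base is locally symmetric if its scalar curvature is
constant. The classification of projective special K\"ahler manifolds
with parallel Ricci tensor follows, as does a rigidity statement for
moduli spaces of Calabi--Yau manifolds of any dimension.
\end{abstract}

\maketitle

\section{Introduction}\label{sect:1}

A projective special K\"ahler manifold is a K\"ahler manifold $(M,g)$
of complex dimension $n$ which is locally a Legendrian submanifold of
$\mathbb{CP}^{2n+1}$, with the metric induced by a compatible
Hermitian form of signature $(n+1,n+1)$. Locally it is determined by
one holomorphic function, the prepotential. The third derivatives of
this function form the cubic form $C$, also called the Yukawa coupling.
These manifolds are the scalar manifolds of vector multiplets in
four-dimensional $N=2$ supergravity. They include the moduli spaces of
Calabi--Yau threefolds with the Weil--Petersson metric; see
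\cite{Fr,St}.

The examples with many isometries are well understood. Cremmer and Van
Proeyen \cite{CVP} classified the symmetric ones, and Ferrara and Van
Proeyen \cite{FVP} determined the Riemannian products. De Wit and Van
Proeyen \cite{dWVP} classified the homogeneous spaces given by cubic
prepotentials, infinitely many of which are not symmetric. For
Calabi--Yau moduli, there are several criteria that lead to a Hermitian
symmetric space: semi-algebraicity of the period image (Friedman and
Laza \cite{FL}), the absence of quantum corrections (Liu and Yin
\cite{LY}) and, for threefolds, a generic Mumford--Tate group whose
derived group is smaller than the symplectic group
\cite[Appendix A]{HSYZ}; compare also \cite{Ce}.

Less is known under a condition on the Ricci tensor alone. Bellucci,
Marrani and Roychowdhury \cite{BMR} considered the Einstein condition
for cubic prepotentials corrected by an imaginary constant, and judged
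it unlikely to hold for that family. In the positive definite
counterpart of special geometry, Tsukada \cite{Ts} proved that Einstein
K\"ahler submanifolds of half dimension in quaternionic projective
space have parallel second fundamental form. In special geometry
itself, the Bochner formula for $C$ shows only that the Einstein
constant lies in the interval $[-(n+1),-2n/3]$, and that its two
endpoints give symmetric spaces (Lemma~\ref{lm:3.1} below). We know of
no earlier solution of the following problem, even for complete
metrics:

\vskip 1mm

{\it Determine all projective special K\"ahler manifolds whose metric
is Einstein. In particular, decide whether there is one that is not
locally symmetric.}

\vskip 1mm

Our first theorem solves this problem in all dimensions. The second
treats variations of Hodge structure of arbitrary weight, under a
weaker condition on the curvature and a global condition on the base.
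The definitions and normalizations are given in Section~\ref{sect:2}.

\begin{them}\label{thm:1.1}
Let $(M,g)$ be a connected projective special K\"ahler manifold of
complex dimension $n\ge1$, not necessarily complete. If
$\Ric=\lambda g$ for a constant $\lambda$, then $(M,g)$ is locally
symmetric, and one of the following holds:
\begin{enumerate}
\item[(i)] $\lambda=-(n+1)$, the cubic form vanishes, and $M$ is
locally isometric to the complex hyperbolic space $\mathbb{CH}^n$;
\item[(ii)] $\lambda=-2n/3$, the dimension $n$ is $1$, $3$, $6$, $9$,
$15$ or $27$, and $M$ is locally isometric to, respectively,
\begin{gather*}
\mathbb{CH}^1,\qquad (\mathbb{CH}^1)^3,\qquad
\mathrm{Sp}(6,\mathbb R)/\mathrm U(3),\qquad
\mathrm{SU}(3,3)/\mathrm S(\mathrm U(3)\times\mathrm U(3)),\\
\mathrm{SO}^*(12)/\mathrm U(6),\qquad
\mathrm E_{7(-25)}/(\mathrm E_6\cdot\mathrm U(1)).
\end{gather*}
\end{enumerate}
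All of these cases occur.
\end{them}

\begin{them}\label{thm:1.2}
Let $S$ be a smooth connected quasi-projective variety carrying a
polarized integral variation of Hodge structure of Calabi--Yau type and
of weight $m\ge2$. If the Weil--Petersson metric has constant scalar
curvature, then it is locally Hermitian symmetric.
\end{them}

The two theorems have the following consequences.

\begin{cor}\label{cor:1.1}
A connected projective special K\"ahler manifold of dimension $n$ with
parallel Ricci tensor is locally symmetric. It is locally isometric to
one of the spaces in Theorem~\ref{thm:1.1} or to
$$
\mathbb{CH}^1\times
\mathrm{SO}_0(2,n-1)/(\mathrm{SO}(2)\times\mathrm{SO}(n-1)),
\qquad n\ge2 .
$$
\end{cor}

\begin{cor}\label{cor:1.2}
Let $\mathcal M$ be a connected component, of positive dimension, of
the moduli space of polarized Calabi--Yau $m$-folds with level
structure, $m\ge3$. If the Weil--Petersson metric has constant scalar
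curvature on a non-empty open subset of $\mathcal M$, then it is
locally Hermitian symmetric on $\mathcal M$. If $m=3$ and the metric is
Einstein, then either the Yukawa coupling vanishes identically or
$h^{2,1}\in\{1,3,6,9,15,27\}$.
\end{cor}

\begin{rem}\label{rem:1.1}
The non-symmetric homogeneous spaces of \cite{dWVP} have constant
scalar curvature. Hence the Einstein condition in
Theorem~\ref{thm:1.1} cannot be weakened to constant scalar curvature,
and quasi-projectivity cannot be omitted from Theorem~\ref{thm:1.2}. We
do not decide whether the local statement of Theorem~\ref{thm:1.1}
extends to weights $m\ge4$.
\end{rem}

\begin{rem}\label{rem:1.2}
The main step towards Theorem~\ref{thm:1.1} is that the Einstein
condition forces the prepotential to be an algebraic function. If the
Einstein constant were in the interior of the above interval, the
metric would then extend to a Zariski open subset of a projective
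variety, and Hodge theory forbids this. Treating $z$ and $\bar z$ as
independent variables goes back to Calabi \cite{Ca}. Hulin \cite{Hu}
used the algebraic nature of the Einstein equation to extend Einstein
germs in complex projective space. Lemma~\ref{lm:3.2} is an elementary
case of the Kempf--Ness principle \cite{KN}.
\end{rem}

Section~\ref{sect:2} sets up adapted coordinates and states the results
that we quote. Section~\ref{sect:3} contains the lemmas, first on the
Einstein equation and then on the monodromy group. The theorems and
corollaries are proved in Section~\ref{sect:4}.

\section{Preliminaries}\label{sect:2}

The indices $i,j,k,l,r$ run from $1$ to $n$, and $a,b$ run from $0$ to
$n$. Repeated indices are summed. For a K\"ahler metric we write
$\Ric_{i\bar j}=-\pa_i\pa_{\bar j}\log\det g$, and we call
$s=g^{i\bar j}\Ric_{i\bar j}$ the scalar curvature.

Let $(V_{\mathbb R},Q)$ be a real symplectic vector space of dimension
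$2n+2$. Let $V$ be its complexification, with the Hermitian form
$h(u,v)=\sqrt{-1}\,Q(u,\bar v)$. A {\it projective special K\"ahler
manifold} is an $n$-dimensional K\"ahler manifold $(M,g)$ with local
holomorphic maps $\Omega:U\to V$ such that
\begin{equation}\label{eqn:2.1}
Q(\Omega,\pa_i\Omega)=0,\qquad h(\Omega,\Omega)>0,\qquad
g_{i\bar j}=-\pa_i\pa_{\bar j}\log h(\Omega,\Omega).
\end{equation}
On overlaps these maps differ by an element of
$\mathrm{Sp}(V_{\mathbb R})$ and a nowhere vanishing holomorphic
factor.

Differentiating the first equation in \eqref{eqn:2.1}, and separating
its symmetric and skew parts, we get
$Q(\pa_i\Omega,\pa_j\Omega)=Q(\Omega,\pa_i\pa_j\Omega)=0$. If
$D_i\Omega$ denotes the component of $\pa_i\Omega$ that is
$h$-orthogonal to $\Omega$, then
\begin{equation}\label{eqn:2.2}
g_{i\bar j}=-h(D_i\Omega,D_j\Omega)/h(\Omega,\Omega).
\end{equation}
Thus $\ell=\mathbb C\Omega$ defines an immersion $U\to\mathbb P(V)$,
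and $L=\operatorname{span}\{\Omega,\pa_i\Omega\}$ is a Lagrangian
subspace on which $h$ has signature $(1,n)$. The spaces $H^{3,0}=\ell$,
$H^{2,1}=\operatorname{span}\{D_i\Omega\}$ and their conjugates form a
variation of Hodge structure of weight three, polarized by $-Q$. The
cubic form is
$$
C_{ijk}=Q(\pa_k\Omega,\pa_i\pa_j\Omega).
$$
It is a symmetric tensor, and it is multiplied by $\mu^2$ when $\Omega$
is replaced by $\mu\Omega$.

\vskip 2mm

Fix $p\in U$. Choose $e_0\in H_p^{3,0}$ and $e_i\in H_p^{2,1}$ with
$h(e_a,e_b)=\eta_{ab}$, where
$\eta=\operatorname{diag}(1,-1,\ldots,-1)$. Define $e^a\in\bar L_p$ by
$Q(e_a,e^b)=\delta_a^b$, and write the vectors of $V$ as
$(x,y)=x^ae_a+y_ae^a$. Then
$$
Q\big((x,y),(x',y')\big)=x\cdot y'-y\cdot x',\qquad
h\big((x,y),(x',y')\big)=x^{T}\eta\,\bar x'-y^{T}\eta\,\bar y'.
$$
Normalize $\Omega$ by $x^0=1$. The functions $z^i=x^i$ are coordinates
centred at $p$, which we call {\it adapted}. They define a unitary
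frame at $p$, and every unitary frame arises in this way.

Put $f=\frac12(y_0+z^iy_i)$. The equation $Q(\Omega,d\Omega)=0$ says
that $df=y_i\,dz^i$. Denoting derivatives of $f$ by subscripts, we
obtain
\begin{equation}\label{eqn:2.3}
y_i=f_i,\qquad y_0=2f-z^if_i,\qquad C_{ijk}=f_{ijk}.
\end{equation}
Moreover, $L$ is the graph $y=A(z)x$ of the symmetric matrix with
entries
\begin{equation}\label{eqn:2.4}
A_{ij}=f_{ij},\qquad A_{0i}=f_i-z^jf_{ij},\qquad
A_{00}=2f-2z^if_i+z^iz^jf_{ij}.
\end{equation}
Since $L_p=\{y=0\}$, we have $f=\sum_{d\ge3}f^{(d)}$ with $f^{(d)}$
homogeneous of degree $d$. By Euler's formula,
\begin{equation}\label{eqn:2.5}
\begin{gathered}
y_0=\sum_d(2-d)f^{(d)},\qquad A_{0i}=\sum_d(2-d)f^{(d)}_i,\\
A_{00}=\sum_d(d-1)(d-2)f^{(d)}.
\end{gathered}
\end{equation}

We shall use the two real analytic functions
\begin{equation}\label{eqn:2.6}
N_1=h(\Omega,\Omega)=1-|z|^2+\sum_i|f_i|^2-|y_0|^2,\qquad
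N_2=\det(I-\eta A\eta\bar A).
\end{equation}
In the basis of $L$ given by the coordinates $x^a$, the Gram matrix of
$h$ is $\eta-A\eta\bar A$, with determinant $(-1)^nN_2$. The basis
$\Omega,\pa_i\Omega$ differs from this one by a matrix of determinant
one. By \eqref{eqn:2.2}, its Gram determinant is $N_1(-N_1)^n\det g$.
Therefore
\begin{equation}\label{eqn:2.7}
\det g=N_2/N_1^{n+1}.
\end{equation}

\vskip 2mm

Next, consider a polarized variation of Hodge structure
$\bigoplus_{d=0}^mH^{m-d,d}$ over an $n$-dimensional complex manifold
$S$. Its polarization gives a flat Hermitian form, again denoted by
$h$. The Hodge decomposition is $h$-orthogonal, and $(-1)^dh$ is
positive on $H^{m-d,d}$. These positive forms define the Hodge metric
$\langle\cdot,\cdot\rangle$. The flat connection is
$\theta+\nabla+\theta^*$, where $\nabla$ is the Chern connection of the
Hodge bundles and $\theta$ is the Higgs field. The curvature of
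$\nabla$ satisfies
\begin{equation}\label{eqn:2.8}
\Theta(u,\bar u)=-[\theta(u),\theta(u)^*],\qquad u\in T^{1,0}S.
\end{equation}

We say that the variation is {\it of Calabi--Yau type} if $H^{m,0}$ is
a line bundle and
$$
\theta:T^{1,0}S\longrightarrow\Hom(H^{m,0},H^{m-1,1})
$$
is an isomorphism. The {\it Weil--Petersson metric} is then
$g_{i\bar j}=-\pa_i\pa_{\bar j}\log h(\Omega,\Omega)$, where $\Omega$
is a local holomorphic frame of $H^{m,0}$. The above isomorphism is a
holomorphic isometry, so it identifies the Levi-Civita connection with
the connection induced by $\nabla$. The formula
$\sigma(u,v)=\theta(u)\theta(v)|_{H^{m,0}}$ defines a holomorphic
section of
$$
\mathcal E=(T^{1,0}S)^*\otimes(T^{1,0}S)^*\otimes
\Hom(H^{m,0},H^{m-2,2}).
$$
By Strominger \cite{St} and Wang \cite{Wa},
\begin{equation}\label{eqn:2.9}
R_{i\bar jk\bar l}=-g_{i\bar j}g_{k\bar l}-g_{i\bar l}g_{k\bar j}
+\langle\sigma_{ik},\sigma_{jl}\rangle,\qquad
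s=-n(n+1)+|\sigma|^2 .
\end{equation}

\vskip 2mm

Finally, we quote four known results.

\vskip 1mm

\noindent{\bf (A)} (Theorem of the fixed part,
\cite[Theorem 7.22]{Sc}.) For a polarized integral variation of Hodge
structure over a smooth connected quasi-projective variety, the Hodge
components of a global flat complex section are flat.

\vskip 1mm

\noindent{\bf (B)} The monodromy representation of such a variation is
semisimple \cite[Theorem 7.25]{Sc}, so the Zariski closure of its image
is reductive. A reductive subgroup of $\mathrm{GL}(V)$ is the full
subgroup fixing its invariant tensors in the spaces
$V^{\otimes\mu}\otimes(V^*)^{\otimes\nu}$ \cite[Proposition 3.1]{De}.

\vskip 1mm

\noindent{\bf (C)} (\cite{CVP}.) The locally symmetric projective
special K\"ahler manifolds are modelled on $\mathbb{CH}^n$ with $C=0$,
on the five irreducible spaces in Theorem~\ref{thm:1.1}(ii), and on the
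products
$$
\mathbb{CH}^1\times
\mathrm{SO}_0(2,n-1)/(\mathrm{SO}(2)\times\mathrm{SO}(n-1)),
\qquad n\ge2.
$$
All of them occur. The products have the potential
$-\log(\operatorname{Im}\tau)-\log q(\operatorname{Im}t)$, with $q$ a
Lorentzian quadratic form in $n-1$ variables. The Ricci tensor is
therefore $-2g$ on the first factor and $-(n-1)g$ on the second.

\vskip 1mm

\noindent{\bf (D)} (\cite{FVP}.) A projective special K\"ahler manifold
that is locally a product of two K\"ahler manifolds of positive
dimension is locally isometric to one of the products in (C).

\section{Lemmas on the Einstein Equation and the Monodromy
Group}\label{sect:3}

In the first four lemmas, $(M,g)$ is a connected projective special
K\"ahler manifold with
\begin{equation}\label{eqn:3.1}
\Ric=(c-n-1)g
\end{equation}
for a real constant $c$.

\begin{lem}\label{lm:3.1}
In adapted coordinates at any point $p$, we have $N_2=N_1^c$ near $p$.
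At $p$ we have
\begin{equation}\label{eqn:3.2}
C_{ikl}\bar C_{jkl}=c\,\delta_{ij},\qquad
\sum_{i,j,k,l}|f_{ijkl}|^2=nc\,(n+3-3c).
\end{equation}
In particular $0\le c\le(n+3)/3$. If $c=0$ or $c=(n+3)/3$, then $M$ is
locally symmetric.
\end{lem}

\begin{proof}
By \eqref{eqn:2.7} and \eqref{eqn:3.1}, the function
$\log N_2-c\log N_1$ is pluriharmonic. By \eqref{eqn:2.6}, its Taylor
series has no purely holomorphic or purely antiholomorphic terms. Hence
it vanishes.

We compare terms of equal bidegree in $(z,\bar z)$ in the identity
$\log N_2=c\log N_1$. We use
$$
\log N_2=-|A_{00}|^2+2\sum_i|A_{0i}|^2-\sum_{i,j}|A_{ij}|^2
-\tfrac12\tr(\eta A\eta\bar A)^2-\cdots
$$
together with \eqref{eqn:2.5}. Bidegree $(1,1)$ gives
$\sum|f^{(3)}_{ij}|^2=c|z|^2$, which is the first equation in
\eqref{eqn:3.2}.

Let $C_k$ be the matrix $(C_{ijk}(p))_{i,j}$ and put $C_z=z^kC_k$.
Bidegree $(2,2)$ gives
\begin{equation}\label{eqn:3.3}
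\sum_{i,j}|f^{(4)}_{ij}|^2=(2-c)\sum_i|f^{(3)}_i|^2+\tfrac c2|z|^4
-\tfrac12\tr(C_z\overline{C_z}C_z\overline{C_z}).
\end{equation}
Apply the operator $\pa_k\pa_l\pa_{\bar k}\pa_{\bar l}$. It sends
$\sum|f_i^{(3)}|^2$ to $nc$, and $|z|^4$ to $2n(n+1)$. Since
$C_k\bar C_k=\bar C_kC_k=cI$, it sends the trace to
$$
2\tr(C_k\bar C_kC_l\bar C_l)+2\tr(C_k\bar C_lC_l\bar C_k)=4nc^2.
$$
Thus, at $p$,
$$
\sum|f_{ijkl}|^2=(2-c)nc+cn(n+1)-2nc^2=nc(n+3-3c).
$$

Finally, the potential $K=-\log N_1$ is the sum of $|z|^2$ and of terms
of degree at least two in both $z$ and $\bar z$. Hence the Christoffel
symbols vanish at $p$, and
$$
\nabla_rR_{i\bar jk\bar l}
=-\pa_r\pa_i\pa_k\pa_{\bar j}\pa_{\bar l}K
=\sum_{t=1}^n f_{tikr}\,\overline{f_{tjl}}\qquad\text{at }p.
$$
If $c(n+3-3c)=0$, this expression vanishes by \eqref{eqn:3.2}. Since
$p$ is arbitrary, it follows that $\nabla R=0$.
\end{proof}

The next inequality holds in arbitrary coordinates. Its left side does
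not involve the metric.

\begin{lem}\label{lm:3.2}
Suppose that $c>0$. In any holomorphic coordinates, and for any
normalization of $\Omega$,
\begin{equation}\label{eqn:3.4}
\sum_{i,j,k}|C_{ijk}|^2\ \ge\ nc\,h(\Omega,\Omega)^2\,(\det g)^{3/n}.
\end{equation}
\end{lem}

\begin{proof}
A unitary linear change of the coordinates alters neither side. So we
may assume that $g=\operatorname{diag}(t_1,\ldots,t_n)$ at the point
considered. Put
$$
w_{ijk}=\frac{|C_{ijk}|^2}{h(\Omega,\Omega)^2\,t_it_jt_k}
\qquad\text{(no summation)}.
$$
These are the squared moduli of the components of $C$ in a unitary
frame, taken with $\Omega$ of unit length. They are symmetric in
$i,j,k$, and \eqref{eqn:3.2} gives $\sum_{j,k}w_{ijk}=c$ for each $i$.
The inequality between the arithmetic and geometric means, with the
weights $w_{ijk}/(nc)$, now yields
$$
\frac1{nc}\sum_{i,j,k}w_{ijk}\,t_it_jt_k\ \ge\
\prod_{i,j,k}(t_it_jt_k)^{w_{ijk}/(nc)}=(t_1\cdots t_n)^{3/n}.
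$$
This is \eqref{eqn:3.4}.
\end{proof}

Let $\mathcal F$ be the projective variety of pairs $(\ell,L)$, where
$\ell$ is a line in a Lagrangian subspace $L\subset V$. Let
$\pi:\mathcal F\to\mathbb P(V)$ be the projection. The hyperplanes
$Q(v,\cdot)=0$ define the standard contact distribution on
$\mathbb P(V)$, whose integral submanifolds have dimension at most $n$.

Take a connected open set $U\subset M$ on which $\Omega$ is defined,
and let $\varphi=(\ell,L):U\to\mathcal F$. Denote by $Y$ the Zariski
closure of $\varphi(U)$. By the identity theorem, $Y$ is irreducible,
and the image of each non-empty open subset of $U$ is Zariski dense in
$Y$. The following lemma is the central point of the argument.

\begin{lem}\label{lm:3.3}
Suppose that $c>0$. If $p\in U$ and $\varphi(p)$ is a smooth point of
$Y$, then $d\pi(T_{\varphi(p)}Y)$ lies in the contact hyperplane.
\end{lem}

\begin{proof}
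Take adapted coordinates at $p$. A Zariski open neighbourhood of
$\varphi(p)$ in $\mathcal F$ is the affine space of pairs $(\zeta,B)$,
where $\zeta\in\mathbb C^n$ and $B$ is a symmetric matrix of size
$n+1$. Such a pair corresponds to
$$
L=\{y=Bx\},\qquad \ell=\mathbb C\,(\hat\zeta,B\hat\zeta),\qquad
\hat\zeta=(1,\zeta).
$$
In this chart $\varphi(z)=(z,A(z))$ and $\varphi(p)=(0,0)$. The contact
form $Q(v,dv)$ pulls back to $\hat\zeta^{T}(dB)\hat\zeta$. So we must
show that $\beta_{00}=0$ for every $(\alpha,\beta)\in T_{(0,0)}Y$.

For $w\in\mathbb C^n$ near $0$, define
\begin{align*}
P_1(\zeta,B;w)&=h\big((\hat\zeta,B\hat\zeta),\Omega(w)\big)\\
&=1-\zeta\cdot\bar w-(B\hat\zeta)_0\,\overline{y_0(w)}
+(B\hat\zeta)_i\,\overline{f_i(w)},\\
P_2(\zeta,B;w)&=\det\big(I-\eta B\eta\,\overline{A(w)}\big).
\end{align*}
These functions are polynomial in $(\zeta,B)$ and antiholomorphic in
$w$. Both are equal to $1$ when $(\zeta,B)=(0,0)$, and also when $w=0$.

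The functions $P_2(\varphi(z);w)$ and $P_1(\varphi(z);w)^c$ are
holomorphic in $(z,\bar w)$ near the origin. By Lemma~\ref{lm:3.1} they
agree for $w=z$, so they agree identically. Consequently, for each
fixed small $w$, the polynomials
\begin{equation}\label{eqn:3.5}
P_1\,\frac{\pa P_2}{\pa\bar w^j}-c\,P_2\,\frac{\pa P_1}{\pa\bar w^j},
\qquad 1\le j\le n,
\end{equation}
vanish on $\varphi(z)$ for all small $z$. They therefore vanish on the
part of $Y$ that lies in the chart.

Let $(\alpha,\beta)\in T_{(0,0)}Y$, and denote by a dot the derivative
at $(0,0)$ in this direction. Differentiating \eqref{eqn:3.5}, we find
that $\dot P_2-c\dot P_1$ is independent of $w$. It vanishes at $w=0$,
so $\dot P_2=c\dot P_1$. Here
\begin{align*}
\dot P_1&=-\alpha\cdot\bar w-\beta_{00}\,\overline{y_0(w)}
+\beta_{0i}\,\overline{f_i(w)},\\
\dot P_2&=-\beta_{00}\,\overline{A_{00}(w)}
+2\beta_{0i}\,\overline{A_{0i}(w)}-\beta_{ij}\,\overline{A_{ij}(w)}.
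\end{align*}
Taking conjugates and inserting \eqref{eqn:2.5}, we obtain the
following identity of power series in $w$:
\begin{equation}\label{eqn:3.6}
\sum_{d\ge3}\Big[\bar\beta_{ij}f^{(d)}_{ij}
+(2d-4+c)\bar\beta_{0i}f^{(d)}_i
+(d-2)(d-1+c)\bar\beta_{00}f^{(d)}\Big]=c\,\bar\alpha\cdot w.
\end{equation}

We first apply \eqref{eqn:3.6} to the vector $d\varphi(\pa/\pa z^r)$.
Its components are $\alpha^i=\delta^i_r$, $\beta_{ij}=C_{rij}(p)$ and
$\beta_{0i}=\beta_{00}=0$. In terms of the constant coefficient
operators
$$
\mathcal C_r=\overline{C_{rij}(p)}\,\frac{\pa^2}{\pa w^i\pa w^j},
$$
the result is
\begin{equation}\label{eqn:3.7}
\mathcal C_rf^{(3)}=c\,w^r,\qquad \mathcal C_rf^{(d)}=0\quad(d\ge4).
\end{equation}

Now let $(\alpha,\beta)\in T_{(0,0)}Y$ be arbitrary, and apply
$\mathcal C_r$ to \eqref{eqn:3.6}. This operator commutes with partial
derivatives and annihilates linear functions. By \eqref{eqn:3.7}, only
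the last two terms with $d=3$ survive, and we get
$$
c\,(2+c)\,\big(\bar\beta_{0r}+\bar\beta_{00}w^r\big)=0 .
$$
Since $c>0$, it follows that $\beta_{00}=0$.
\end{proof}

\begin{lem}\label{lm:3.4}
Suppose that $c>0$. Then the image of $U$ in $\mathbb P(V)$ is
contained in an irreducible projective variety $X$ of dimension $n$,
and is Zariski dense in $X$.
\end{lem}

\begin{proof}
Put $X=\pi(Y)$. This is an irreducible projective variety in which the
image of $U$ is Zariski dense. Since $U$ is immersed, $\dim X\ge n$.

On the smooth locus $Y_{\rm reg}$, the condition that $d\pi(TY)$ lie in
the contact hyperplane is Zariski closed. By Lemma~\ref{lm:3.3} it
holds on $\varphi(U)\cap Y_{\rm reg}$, which is Zariski dense. Hence it
holds on all of $Y_{\rm reg}$. At a general point of $Y$, the map
$d\pi$ is onto the tangent space of $X$. So a dense open subset of $X$
is an integral submanifold of the contact distribution, and
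$\dim X\le n$.
\end{proof}

\vskip 2mm

In the remaining two lemmas, $S$ and the variation are as in
Theorem~\ref{thm:1.2}. Fix $p\in S$, and let $V$ now denote the fibre
at $p$ of the complex local system. Let
$\Gamma\subset\mathrm{GL}(V)$ be the monodromy group, $G$ its Zariski
closure, and $\mathfrak g$ the Lie algebra of $G$. The first lemma is a
standard consequence of the theorem of the fixed part.

\begin{lem}\label{lm:3.5}
For every $u\in T_p^{1,0}S$, the endomorphism $\Theta(u,\bar u)$ of $V$
belongs to $\mathfrak g$ and preserves each $H_p^{m-d,d}$.
\end{lem}

\begin{proof}
A $G$-invariant tensor extends to a global flat section of the
corresponding tensor variation. By (A), each Hodge component $t$ of
this section is flat. The terms $\theta t$, $\nabla t$ and $\theta^*t$
have different Hodge types, so each of them vanishes. Thus $\theta(u)$
and $\theta(u)^*$ annihilate all $G$-invariant tensors. By (B), they
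belong to $\mathfrak g$. The assertion now follows from
\eqref{eqn:2.8}.
\end{proof}

An element $\gamma\in\mathrm{GL}(V)$ that preserves the Hodge
decomposition at $p$ acts on
$T_p^{1,0}S=\Hom(H_p^{m,0},H_p^{m-1,1})$. Hence it acts on
$\mathcal E_p$.

\begin{lem}\label{lm:3.6}
Suppose that the scalar curvature is a constant $s_0$. If $\gamma\in G$
preserves the Hodge decomposition at $p$, then
$\langle\gamma\cdot\sigma_p,\sigma_p\rangle=|\sigma_p|^2$.
\end{lem}

\begin{proof}
For a function $N(z,w)$ that is holomorphic in $(z,\bar w)$, put
$$
\mathsf g_{ij}=-\frac{\pa^2\log N}{\pa z^i\pa\bar w^j},\qquad
s[N]=-(\mathsf g^{-1})_{ji}\,
\frac{\pa^2\log\det\mathsf g}{\pa z^i\pa\bar w^j}.
$$
The function $N'=N^{n+1}\det\mathsf g$ is a polynomial in $N$ and its
derivatives, and $s[N]$ is defined where $NN'\ne0$. The value of $s[N]$
is unaffected by separate holomorphic coordinate changes in $z$ and in
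$w$. It is also unaffected by multiplying $N$ by nowhere vanishing
holomorphic functions of $z$ or of $\bar w$. For a fixed large integer
$\nu$,
$$
\Phi[N]=(NN')^\nu\,(s[N]-s_0)
$$
is a polynomial in $N$ and finitely many of its derivatives.

On the universal cover $\tilde S$, we regard $H^{m,0}$ as a subbundle
of the trivial bundle with fibre $V$. Local holomorphic frames $\Omega$
of $H^{m,0}$ give functions $N(z,w)=h(\Omega(z),\Omega(w))$. The
resulting $s[N]$ is a well defined function, holomorphic in
$(z,\bar w)$, on the complement of a proper analytic subset of the
product of $\tilde S$ with its conjugate manifold. This complement is
connected and dense, and it contains the diagonal. On the diagonal,
$s[N]$ is the scalar curvature $s_0$. Hence $s[N]\equiv s_0$. By
continuity, $\Phi[N]\equiv0$ near every pair of points of $\tilde S$,
for all choices of local frames and coordinates.

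Fix a frame $\Omega$ and coordinates centred at a lift $\tilde p$ of
$p$. For $\gamma\in\mathrm{GL}(V)$, put
$$
N_\gamma(z,w)=h(\gamma\Omega(z),\Omega(w)).
$$
If $\gamma\in\Gamma$, then $\gamma\Omega(z)$ is a frame of $H^{m,0}$
near the image of $\tilde p$ under a deck transformation, written in
the transported coordinates. Therefore $\Phi[N_\gamma](0,0)=0$. The
left side is a polynomial in the entries of $\gamma$, so
\begin{equation}\label{eqn:3.8}
\Phi[N_\gamma](0,0)=0\qquad\text{for all }\gamma\in G.
\end{equation}

To evaluate this, take a unit vector $e_0\in H_p^{m,0}$ and an
orthonormal basis $\{e_i\}$ of $H_p^{m-1,1}$. We may choose the frame
and the coordinates so that
$$
\Omega(z)=e_0+z^ie_i+\psi(z),\qquad
\psi(z)\in\bigoplus_{d\ge2}H_p^{m-d,d}.
$$
By Griffiths transversality,
$\psi(z)=\frac12z^iz^j\sigma_{ij}e_0+O(|z|^3)$, where $\sigma_{ij}$ is
evaluated at $p$.

Let $\gamma\in G$ preserve the Hodge decomposition, and write
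$\gamma e_0=\chi e_0$. Define new linear coordinates $z'$ by
$z'^ie_i=\chi^{-1}z^i\gamma e_i$. Then
$$
\chi^{-1}\gamma\Omega(z)=e_0+z'^ie_i+\psi'(z'),\qquad
\psi'(z')=\tfrac12z'^iz'^j(\gamma\cdot\sigma_p)_{ij}e_0+O(|z'|^3),
$$
and $\psi'$ again takes its values in $\bigoplus_{d\ge2}H_p^{m-d,d}$.
It follows that
$$
\chi^{-1}N_\gamma=1-z'\cdot\bar w+h(\psi'(z'),\psi(w)).
$$
In particular $N_\gamma N_\gamma'\ne0$ at $(0,0)$, and
\begin{align*}
-\log(\chi^{-1}N_\gamma)={}&z'\cdot\bar w+\tfrac12(z'\cdot\bar w)^2\\
&-\tfrac14\big\langle(\gamma\cdot\sigma_p)_{ik},\sigma_{jl}\big\rangle
z'^iz'^k\bar w^j\bar w^l+\cdots .
\end{align*}
The omitted terms have degree at least two in each of $z'$ and
$\bar w$, and total degree at least five. Hence
$$
s[N_\gamma](0,0)=-n(n+1)+\langle\gamma\cdot\sigma_p,\sigma_p\rangle .
$$
By \eqref{eqn:3.8} this number is $s_0$, and by \eqref{eqn:2.9} we have
$s_0=-n(n+1)+|\sigma_p|^2$. The lemma follows.
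\end{proof}

\section{Proofs of the Theorems and Corollaries}\label{sect:4}

We first exclude the values of the Einstein constant that were left
open by Lemma~\ref{lm:3.1}.

\begin{lem}\label{lm:4.1}
No projective special K\"ahler manifold satisfies \eqref{eqn:3.1} with
$0<c<(n+3)/3$.
\end{lem}

\begin{proof}
Suppose that one does, and put $\kappa=(n+3-3c)/n>0$. Let $U$ and $X$
be as in Lemma~\ref{lm:3.4}. Choose $p\in U$ whose image is a smooth
point of $X$. Since $\dim X=n$, a neighbourhood of $p$ is identified
with an open subset of $X_{\rm reg}$.

Take the linear coordinates $(x,y)$ on $V$ that are adapted to $p$, and
put $z^i=x^i/x^0$. Define
$$
S=\{q\in X_{\rm reg}:\ x^0\ne0\ \text{ and }\
dz^1\wedge\cdots\wedge dz^n\ne0\ \text{ at }q\}.
$$
This is a Zariski open subset of $X$ containing $p$. It is therefore a
smooth connected quasi-projective variety.

The lift $\Omega:S\to V$ normalized by $x^0=1$ is single valued and
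holomorphic. It satisfies $Q(\Omega,d\Omega)=0$ by the identity
theorem. The $z^i$ are local coordinates at every point of $S$. So
$f=\frac12(y_0+z^iy_i)$ and all its derivatives with respect to the
$z^i$ are holomorphic functions on $S$, and \eqref{eqn:2.3} and
\eqref{eqn:2.4} hold on $S$. The functions $N_1$ and $N_2$ are real
analytic on $S$. Moreover, \eqref{eqn:2.7} holds for
$g_{i\bar j}=-\pa_i\pa_{\bar j}\log N_1$ wherever $N_1>0$.

Let $S_0$ be the connected component of $\{N_1>0\}\subset S$ that
contains $p$. By Lemma~\ref{lm:3.1} and analytic continuation,
$N_2=N_1^c$ on $S_0$. Hence
\begin{equation}\label{eqn:4.1}
\det g=N_1^{\,c-n-1}>0\qquad\text{on }S_0.
\end{equation}
The form $g$ is positive definite at $p$ and nowhere degenerate on
$S_0$, so it is positive definite on $S_0$. Thus $(S_0,g)$ is a
projective special K\"ahler manifold, and by \eqref{eqn:4.1} it
satisfies \eqref{eqn:3.1} with the same $c$. Now Lemma~\ref{lm:3.2} and
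\eqref{eqn:4.1} give
\begin{equation}\label{eqn:4.2}
\sum_{i,j,k}|f_{ijk}|^2\ \ge\ nc\,N_1^{\,2+3(c-n-1)/n}
=nc\,N_1^{-\kappa}\qquad\text{on }S_0.
\end{equation}

Suppose that $S_0\neq S$. Then $S_0$ has a boundary point $q\in S$, and
$N_1(q)=0$. As we approach $q$ within $S_0$, the right side of
\eqref{eqn:4.2} tends to infinity. The left side stays bounded, because
it is continuous on $S$. This is impossible, so $S_0=S$.

We have obtained a polarized variation of Hodge structure over the
quasi-projective variety $S$, on the trivial local system with fibre
$V_{\mathbb R}$. The lattice spanned by a symplectic basis of
$V_{\mathbb R}$ makes it integral. Apply (A) to the constant section
$\Omega(p)$. Its $(3,0)$-component is flat, and it equals $\Omega(p)$
at $p$. Hence $\Omega(p)\in H_q^{3,0}=\mathbb C\Omega(q)$ for all
$q\in S$. This is absurd, since $S$ is a subvariety of $\mathbb P(V)$
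of dimension $n\ge1$.
\end{proof}

\noindent{\it Proof of Theorem \ref{thm:1.1}.}

Put $c=\lambda+n+1$. By Lemmas~\ref{lm:3.1} and~\ref{lm:4.1}, either
$c=0$ or $c=(n+3)/3$, and $M$ is locally symmetric.

If $c=0$, then $C=0$ by \eqref{eqn:3.2}. Hence $f=0$ and
$N_1=1-|z|^2$, which is case (i).

If $c=(n+3)/3$, then $\lambda=-2n/3$ and $C\ne0$. The irreducible
spaces in (C) are all Einstein. A product in (C) is Einstein precisely
when $n=3$, and then it is $(\mathbb{CH}^1)^3$. This gives the list in
(ii), and it also shows that every case occurs. \qed

\vskip 3mm

\noindent{\it Proof of Theorem \ref{thm:1.2}.}

Let $p\in S$ and $u\in T_p^{1,0}S$, and put $\xi=\Theta(u,\bar u)$. By
Lemma~\ref{lm:3.5}, the elements $\exp(t\xi)$ belong to $G$ and
preserve the Hodge decomposition at $p$. By Lemma~\ref{lm:3.6},
$\langle\exp(t\xi)\cdot\sigma_p,\sigma_p\rangle$ is independent of $t$.
Differentiating at $t=0$, we get
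$$
\langle\xi\cdot\sigma_p,\sigma_p\rangle=0.
$$

The Hermitian holomorphic bundle $\mathcal E$ is built from the Hodge
bundles by tensor operations. So its Chern curvature in the direction
$(u,\bar u)$ is the natural action of $\xi$. The section $\sigma$ is
holomorphic, and $|\sigma|^2$ is constant by \eqref{eqn:2.9}. The
Bochner formula therefore gives
$$
0=(\pa\bar\pa|\sigma|^2)(u,\bar u)
=|\nabla_u\sigma|^2-\langle\xi\cdot\sigma_p,\sigma_p\rangle
=|\nabla_u\sigma|^2 .
$$
As $p$ and $u$ are arbitrary, $\sigma$ is parallel. By
\eqref{eqn:2.9}, the curvature tensor is parallel as well. \qed

\vskip 3mm

\noindent{\it Proof of Corollary \ref{cor:1.1}.}

A parallel Ricci tensor has constant eigenvalues, and its eigenspaces
form parallel complex distributions. If there is only one eigenvalue,
Theorem~\ref{thm:1.1} applies. Otherwise the manifold is locally a
product of two K\"ahler manifolds by de Rham's theorem, and (D)
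applies. \qed

\vskip 3mm

\noindent{\it Proof of Corollary \ref{cor:1.2}.}

Here a Calabi--Yau $m$-fold is a smooth projective variety $Z$ with
trivial canonical bundle and $H^j(Z,\mathcal O_Z)=0$ for $0<j<m$, and
the level is at least three. Then $\mathcal M$ is smooth and
quasi-projective, and it carries a family that is locally the Kuranishi
family; see \cite{Vi} and \cite[Section 2.1]{LY}. The primitive middle
cohomology of this family is a polarized integral variation of
Calabi--Yau type. By \cite{Ti}, the metric defined in
Section~\ref{sect:2} is the Weil--Petersson metric of $\mathcal M$.

This metric is real analytic. So its scalar curvature is constant on
$\mathcal M$ once it is constant on a non-empty open subset, and
Theorem~\ref{thm:1.2} gives the first assertion. For $m=3$, the space
$\mathcal M$ is projective special K\"ahler of dimension $h^{2,1}$, and
its cubic form is the Yukawa coupling. The second assertion then
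follows from Theorem~\ref{thm:1.1}. \qed

\end{document}
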